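\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}

\begin{document}
\title{Smooth strictly convex billiards can have\\ positive metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are $C^\infty$ convex billiard tables with everywhere
positive curvature and positive metric entropy. They are $C^2$-dense among
all tables of positive curvature, and the Lyapunov exponent can be made
positive outside a set of arbitrarily small measure. The proof bounds the
drop of the integrated Lyapunov exponent under a random smooth perturbation
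of the boundary.
\end{abstract}

\section*{Introduction}

Our subject is the compatibility of two properties of a plane convex
billiard: smoothness of the boundary, and chaotic motion on a set of positive
measure. Convexity alone does not prevent chaos, as Bunimovich's stadium
shows~\cite{Bu}. Many other hyperbolic tables with focusing arcs are
known~\cite{Wo,Ma,Do}, including strictly convex ones with
corners~\cite{BZZ}. The convex examples among them are not $C^2$.

Smoothness, on the contrary, forces some regular motion. By Lazutkin's
theorem~\cite{La}, a $C^\infty$ table of positive curvature has invariant
curves filling a set of positive measure. A generic smooth table also has
horseshoes~\cite{Ch,BDLGT}, but these have measure zero. The following
question has been open for a long time; see Gutkin's survey~\cite{Gu}, and
\cite[Section 3]{Ha} for the related coexistence problem for twist maps.

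\begin{question}\label{q1}
Is there a smooth strictly convex table, or even a convex table of class
$C^2$, whose billiard map has positive metric entropy?
\end{question}

Let $\T=\R/2\pi\mathbb Z$. By a \emph{table} we mean a convex body with $C^2$
boundary of positive curvature. We identify it with its support function
$p\in C^2(\T)$, so that $p+p''>0$ is the radius of curvature, and we put
$$\cT_K=\{p:\ \|p\|_{C^2}<K,\ p+p''>1/K\}.$$
An oriented line has coordinates $(\varphi,I)\in\T\times\R$, the angle of its
normal and its signed distance to the origin. The billiard map $f=f_p$ acts
on the lines which cross the table and preserves $\omega=d\varphi\wedge dI$.
We write $m$ for the normalized area on this annulus, and we measure tangent
vectors with the Euclidean norm of the coordinates $(\varphi,I)$. The
Lyapunov exponent $\lambda(x)=\lim\frac1n\log\|Df^n(x)\|$ exists almost
everywhere.

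\begin{ttt}\label{main}
For every table $p$ and every $\epsilon>0$ there is $\chi>0$ with the
following property. For every $\delta>0$ there is a $C^\infty$ table
$\tilde p$ such that $\|\tilde p-p\|_{C^2}<\epsilon$ and the billiard map of
$\tilde p$ satisfies $m\{\lambda\ge\chi\}>1-\delta$.
\end{ttt}

Lazutkin's theorem shows that $\delta=0$ is impossible. We deduce
Theorem~\ref{main} from a criterion which involves finitely many iterates.

\begin{defi}
A line $x$ is $(\chi,\ell)$-hyperbolic if every unit vector $v$ at $x$
satisfies $\max(|Df^\ell v|,|Df^{-\ell}v|)>e^{\chi\ell}$. A table is almost
$(\chi,\ell)$-hyperbolic if the other lines form a set of measure less than
$\ell^{-3}$.
\end{defi}

\begin{ttt}\label{criterion}
Given $K,\chi,\delta>0$, the following holds for all large $\ell$. If
$p\in\cT_K$ is almost $(\chi,\ell)$-hyperbolic, then there is a $C^\infty$
table, $\delta$-close to $p$ in the $C^2$ norm, for which
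$m\{\lambda\ge\chi/2\}>1-\delta$.
\end{ttt}

In particular, the answer to Question~\ref{q1} is yes.

\begin{cor}\label{entropy}
The $C^\infty$ tables with positive metric entropy are $C^2$-dense among all
tables. For each of them, a set of positive measure filled with invariant
curves coexists with a set of positive measure on which an iterate of the
billiard map is Bernoulli.
\end{cor}

One step of the proof has a parallel in Tahzibi's work on almost robust
ergodicity~\cite{Ta}. He bounds the measure of the bad ergodic components of
a diffeomorphism by the amount by which an integrated Lyapunov exponent can
drop. Near a continuity point of the exponents this amount is small, so the
desired property holds outside a set of small measure. We also bound a bad
set by a drop, namely the drop of the integrated exponent between a finite
time and infinity. The drop is caused by vectors which are first expanded and
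then contracted, as in the work of Ma\~n\'e, Bochi and Viana~\cite{Bo,BV}.
Baire's theorem does not provide smooth continuity points, so the main work
is to show that the drop is small for a random smooth table.

We borrow several ideas. The comparison of times $n$ and $2n$ is
familiar from Schr\"odinger cocycles~\cite{GS}. Our use of monotonicity in a
random parameter is Wegner's~\cite{We}. Distortion is controlled by Yomdin's
method~\cite{Yo}, which was applied to Lyapunov exponents on surfaces
in~\cite{BCS,Bg}.

The closest earlier results known to us concern other classes of maps. Berger
and Turaev~\cite{BT} create positive metric entropy by $C^\infty$-small
perturbations of area-preserving diffeomorphisms having a non-hyperbolic
periodic point. They use perturbations localized in phase space, whereas a
change of a billiard table affects all lines through an arc. Blumenthal, Xue
and Young~\cite{BXY} obtain positive exponents for standard maps with noise
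which is renewed at each step. Our table is chosen once, and the dynamics is
deterministic.

Our tables are not analytic, the approximation is only in the $C^2$ topology,
and we do not claim that $f$ is ergodic on $\{\lambda>0\}$. In particular we
leave open:

\begin{question}
Are there tables of positive metric entropy which are arbitrarily close to
the disc in the $C^\infty$ topology?
\end{question}

\section{Preliminary}

An impact is described by the angle $\psi\in\T$ of the outer normal and the
angle $\theta\in(0,\pi)$ between the trajectory and the boundary. The
incoming and outgoing lines are $L_-(\psi,\theta)$ and $L_+(\psi,\theta)$,
where
\begin{equation}\label{L}
L_\pm(\psi,\theta)=\big(\psi\pm\theta,\ p(\psi)\cos\theta\pm
p'(\psi)\sin\theta\big);
\end{equation}
see~\cite{BM}. Thus $f=L_+\circ L_-^{-1}$, and both $L_\pm$ have Jacobian
$-(p+p'')\sin\theta$. We regard $\psi$ and $\theta$ as functions of the
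incoming line. For $p\in\cT_K$ we get, with $C=C(K)$,
\begin{equation}\label{basic}
\|Df\|\le \frac C{\sin\theta},\qquad m\{\sin\theta<a\}\le Ca^2,\qquad
\int\|Df\|\,dm\le C .
\end{equation}
Comparison with inner and outer tangent discs shows that the two chords at an
impact have lengths between $C^{-1}\sin\theta$ and $C\sin\theta$.

We also use the Jacobi coordinates $(J,J')$, the transverse displacement and
the angular variation just before an impact~\cite{CM}. They differ from
$(d\varphi,dI)$ by a bounded linear change with bounded inverse. Let $k_t$ be
the curvature at the $t$-th impact and $\tau_t$ the length of the chord
arriving there. The derivative of the $t$-th step is
$$-\mat1{\tau_{t+1}}01\mat10{-2k_t/\sin\theta_t}1 .$$
Fix $\epsilon_1>0$, replace $k_t$ by $k_t+\epsilon_1\cos\Theta_t$, and pass
to the coordinates $(J/\sqrt{\tau_t},\sqrt{\tau_t}J')$. The matrix becomes
\begin{equation}\label{At}
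A_t=-\mat1101\mat{a_t}00{a_t^{-1}}\mat10{-c_t-d_t\cos\Theta_t}1,
\end{equation}
where $a_t,c_t,d_t$ lie in a compact subset of $(0,\infty)$ which depends
only on $K$ and $\epsilon_1$. The next lemma is a form of Furstenberg's
theorem, and its proof is standard~\cite{Fu,SVW}.

\begin{lem}\label{furst}
Let the $\Theta_t$ be independent and uniform in $\T$. There is
$c=c(K,\epsilon_1)>0$ such that, for large $\ell$ and with probability at
least $1-e^{-c\ell}$, every unit vector $v$ satisfies
$$\max\big(|A_{\ell-1}\cdots A_0v|,\ |(A_{-1}\cdots A_{-\ell})^{-1}v|\big)
\ge e^{c\ell}.$$
\end{lem}

\begin{proof}
Let $\pi$ be the quasi-regular unitary representation of $SL(2,\R)$ on
$L^2(\R P^1)$. We claim that $\|\E\,\pi(A_{t+1}A_t)\|$ is bounded away from
$1$. If not, there are parameters and unit vectors $u,u'\geq 0$ for which
$\E\|\pi(A_{t+1}A_t)u-u'\|^2$ is arbitrarily small. Take limits of the
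parameters and of the probability measures with densities $u^2,u'^2$. This
gives measures $\nu,\nu'$ with $A_{t+1}A_t\nu=\nu'$ for all
$\Theta_t,\Theta_{t+1}$. Varying $\Theta_t$, we see that $\nu$ is invariant
under a nontrivial lower triangular shear. So it is the Dirac mass at the
vertical direction. Varying $\Theta_{t+1}$, we get the same for $A_t\nu$. But
$A_t$ does not fix the vertical direction, and the claim follows.

Since $\langle\pi(B)1,1\rangle\ge\|B\|^{-1}$, independence gives $c'>0$ such
that $\E\|B\|^{-1}\le Ce^{-4c'k}$ for each product $B$ of $k$ consecutive
matrices. So, outside probability $Ce^{-2c'\ell}$, both
$B_+=A_{\ell-1}\cdots A_2$ and $B_-=(A_{-1}\cdots A_{-\ell})^{-1}$ have norm
at least $e^{2c'\ell}$. Fix them, and let $v_\pm$ be their most contracted
directions. If the maximum in the statement is less than $e^{c'\ell}$ for
some $v$, then the direction $A_1A_0v_-$ is within $Ce^{-c'\ell}$ of $v_+$.
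Either $v_-$ is uniformly transverse to the vertical, or $A_0v_-$ is so for
all $\Theta_0$. Using $\Theta_0$ in the first case and $\Theta_1$ in the
second, we see that this event has probability at most $Ce^{-c'\ell/2}$.
Take $c=c'/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{criterion}]
We may suppose that $p$ is a trigonometric polynomial. Fix $K$ with
$p\in\cT_K$, a small $\epsilon_1>0$, and the constant $c$ of
Lemma~\ref{furst}. Almost every orbit has pairwise distinct impact points.
Indeed, the lifted function $\psi\circ f^k-\psi$ is analytic, and it is not
constant because it is positive and tends to $0$ with $\theta$.

Let $\ell$ be large. Cut the boundary into short arcs, and take smooth
functions $0\le\phi_i\le1$ supported inside these arcs. We can arrange that,
for $x$ outside a set of measure $\ell^{-4}$, the first $2\ell+1$ impacts of
$x$ have $\sin\theta\ge\ell^{-3}$ and lie in the interiors of the sets
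$\{\phi_i=1\}$, with distinct indices $i$. Let $s$ be arclength. Move the
boundary along its outer normal by
$$\epsilon_1q^{-2}\sum_i\phi_i(s)\cos(qs+\Omega_i),$$
where the $\Omega_i$ are independent and uniform in $\T$. As $q\to\infty$,
the curvature changes by $\epsilon_1\sum\phi_i\cos(qs+\Omega_i)+o(1)$. If
$\epsilon_1$ is small in terms of $p,K,\epsilon$ and $q$ is large, the new
table lies in $\cT_K$ and is $\epsilon/2$-close to $p$.

Fix $x$ as above. Its new orbit segment converges to the old one as
$q\to\infty$. The line arriving at the arc $i$ depends only on the phases of
the arcs visited before. It meets the new boundary at a parameter $s$ which
is within $O(q^{-2})$ of the parameter where it meets the old one. Hence the
phases $qs+\Omega_i$ at the successive impacts converge in law to independent
uniform variables, and the derivatives converge in law to the
matrices~\eqref{At}. The coordinate changes cost only a power of $\ell$. By
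Lemma~\ref{furst}, $f^\ell x$ is $(c/2,\ell)$-hyperbolic with probability at
least $1-2e^{-c\ell}$ once $q$ is large.

Integrating over $x$ and using the invariance of $m$, we find a realization
which is almost $(c/2,\ell)$-hyperbolic. This works for every large $\ell$,
with the same $K$ and $c$. Theorem~\ref{criterion} now gives the result with
$\chi=c/4$.
\end{proof}

\section{The drop of the integrated exponent}

In the rest of the paper, the constants $C$ depend only on $K$. Let $p$ be as
in Theorem~\ref{criterion}. Almost $(\chi,\ell)$-hyperbolicity is a
$C^2$-open condition, by Fatou's lemma. So we may assume that $p$ is a
trigonometric polynomial.

We first define the random table. Put
$$H_j=(3/2)^j,\qquad R_j=\lceil\exp(H_j^{2/3})\rceil,\qquad
b_j=R_je^{-2H_j},$$
and choose $j_0$ with $\ell^2\le H_{j_0-1}<\frac32\ell^2$. Let $q_{j_0-1}$ be
a large integer, greater than the degree of $p$, and let $q_j=R_j^3q_{j-1}$
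for $j\ge j_0$. The Fej\'er polynomial
$$F_j(\psi)=\Big(\frac{\sin(q_j\psi/2)}{q_j\sin(\psi/2)}\Big)^2$$
has degree less than $q_j$ and mean $1/q_j$, and its translates by the
multiples of $2\pi/q_j$ add up to $1$. Let $D_j$ be the de la Vall\'ee
Poussin kernel whose Fourier coefficients equal $1$ up to the frequency
$q_j/R_j$. For the normalized measure on $\T$ we have $\|D_j\|_1\le3$ and
$\|D_j\|_\infty\le4q_j/R_j$. So $W_j=F_j-F_j*D_j$ satisfies
\begin{equation}\label{positive}
W_j\ge-4/R_j\ \text{ on }\T,\qquad W_j(\psi)\ge1/4\ \text{ for }
|\psi|\le\pi/q_j .
\end{equation}
Let $\xi_{j,i}$ be independent and uniform in $[-1,1]$. Define the
trigonometric polynomials $V_j$ of mean zero, and the table $\tilde p$, by
$$V_j''(\psi)=b_j\sum_{i=1}^{q_j}\xi_{j,i}W_j(\psi-2\pi i/q_j),\qquad
\tilde p=p+\sum_{j\ge j_0}V_j .$$
The frequencies of $V_j$ lie between $q_j/R_j$ and $q_j$. The inequalities of
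Bohr and Bernstein give
\begin{equation}\label{Vj}
|V_j''|\le4b_j,\qquad |V_j|+|V_j'|\le Cb_jR_j/q_j,\qquad
|V_j^{(r+2)}|\le4b_jq_j^r .
\end{equation}
Since $\log q_j=\log q_{j_0-1}+O(H_j^{2/3})$, every realization of $\tilde p$
is $C^\infty$. For large $\ell$, it and all its partial sums lie in
$\cT_{2K}$ and are $e^{-\ell^2}$-close to $p$ in $C^2$. From now on
$f=f_{\tilde p}$.

\begin{defi}
Let $v\ne0$ be a vector at $x$ and $w_t=\log|Df^tv|$. An integer interval
$[a,b]$ is an $h$-peak of $v$ if some $t\in[a,b]$ satisfies
$w_t\ge\max(w_a,w_b)+h$. It is minimal if it contains no smaller $h$-peak. It
is simple if it is minimal and does not contain two $\frac23h$-peaks with
disjoint interiors.
\end{defi}

The following estimate will be proved in Section~\ref{rare}.

\begin{pro}\label{wegner}
Let $S_j$ be the set of lines $x$ at which some vector has a simple
$H_j$-peak $[0,k]$, with $k\le H_j^{6/5}$ and $\sin\theta(f^tx)\ge H_j^{-2}$
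for $0\le t\le k$. If $\ell$ is large in terms of $K$, then
$\E\,m(S_j)\le R_j^{-1/3}$ for all $j\ge j_0$, whatever the choice of
$q_{j_0-1}$.
\end{pro}

We need an elementary bound for matrices $A_1,\dots,A_n\in SL(2,\R)$. If
$v_0\neq0$ and $v_t=A_tv_{t-1}$, then
\begin{equation}\label{triangular}
\|A_n\cdots A_1\|\le\Big(1+\sum_t\|A_t\|\Big)
\frac{|v_0|\,|v_n|}{\min_{0\le t\le n}|v_t|^2}.
\end{equation}
To see this, use orthonormal frames whose first vectors are $v_t/|v_t|$. The
matrices become upper triangular, with corner entries $e_t$ satisfying
$|e_t|\le\|A_t\|$. The product has diagonal entries $(|v_n|/|v_0|)^{\pm1}$
and corner entry $|v_0||v_n|\sum e_t/(|v_{t-1}||v_t|)$.

\begin{proof}[Proof of Theorem~\ref{criterion}]
Call $x$ \emph{good} if it is $(0.9\chi,\ell)$-hyperbolic for $f$ and
$\|Df^t(x)\|\le\exp(\ell^{1.1})$ for $|t|\le\ell$. We claim that, if
$q_{j_0-1}$ is large, then for every realization
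\begin{equation}\label{good}
m\{x\text{ is not good}\}\le C\ell^{-3}.
\end{equation}
Outside a set of this measure, $x$ is $(\chi,\ell)$-hyperbolic for $f_p$ and
its $f_p$-orbit has $\sin\theta\ge\ell^{-2}$ for $|t|\le\ell$. As
$q_{j_0-1}\to\infty$, $\tilde p$ tends to $p$ in $C^1$, uniformly over all
realizations. So the orbit segment of $f$ tends to that of $f_p$. Along these
segments the derivatives have norm at most $C\ell^2$ and differ by at most
$C\ell^4e^{-\ell^2}+o(1)$. Hence the products of at most $\ell$ of them
differ by less than $1$, which proves the claim.

Let $N_n(h,x)$ be the largest number of $h$-peaks with disjoint interiors
that a single vector at $x$ has in $[0,n]$. Put
$N_n(h)=\E\int N_n(h,x)\,dm$.

\begin{lem}\label{count}
For all $n\ge1$ and $h>\ell^{1.1}$ we have $N_n(h)\le Cnh^{-6/5}$.
\end{lem}

\begin{proof}
Let $t$ maximize $w$ on an $h$-peak. If $f^tx$ were good, then both ends of
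the peak would be more than $\ell$ away from $t$, and one of $w_{t\pm\ell}$
would exceed $w_t$. So $f^tx$ is not good, and $N_n(h)\le Cn\ell^{-3}$
by~\eqref{good}. This proves the lemma for $h\le H_{j_0-1}$.

Let $j\ge j_0$. Take a largest family of $H_j$-peaks, and shrink each of them
to a minimal one. Each non-simple member contains two $H_{j-1}$-peaks, so
there are at most $\frac12N_n(H_{j-1},x)$ of these. At most $nH_j^{-6/5}$
members are longer than $H_j^{6/5}$. Each remaining member either contains a
time with $\sin\theta<H_j^{-2}$ or starts at a point of $S_j$. By the
invariance of $m$, \eqref{basic} and Proposition~\ref{wegner},
$$N_n(H_j)\le\tfrac12N_n(H_{j-1})+CnH_j^{-6/5}.$$
Since $(3/2)^{6/5}<2$, induction gives the bound for $h=H_j$. The other
values follow by monotonicity in $h$.
\end{proof}

Let $\Lambda_n=\frac1n\E\int\log\|Df^n\|\,dm$. By the subadditive ergodic
theorem, $\Lambda_n$ tends to $\Lambda=\E\int\lambda\,dm$. To compare
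$\Lambda_n$ with $\Lambda_{2n}$, write $A=Df^n(x)$, $B=Df^n(f^nx)$ and
$$\Delta=\log\frac{\|A\|\|B\|}{\|BA\|},\qquad
Z=1+\sum_{t=n}^{2n-1}\|Df(f^tx)\| .$$
Take a unit vector $v$ with $|Av|=\|A\|$, and let $v_t=Df^tv$. From
$\|B\|\le\|BA\|\|A\|$ we get $|v_n|\ge e^{\Delta/2}$. We also have
$|v_{2n}|\le\|BA\|=e^{-\Delta}|v_n|\|B\|$. Bounding $\|B\|$
by~\eqref{triangular}, we obtain
$$\min_{n\le t\le2n}|v_t|^2\le Ze^{-\Delta}|v_n|^2 .$$
So $v$ has an $h$-peak in $[0,2n]$ whenever $\Delta\ge2h+\log Z$. By Jensen's
inequality and~\eqref{basic}, $\int\log Z\,dm\le\log(Cn)$. For $n\ge\ell^2$,
Lemma~\ref{count} therefore gives
$$2n(\Lambda_n-\Lambda_{2n})=\E\int\Delta\,dm\le
\log(Cn)+2n^{5/6}+2\int_{n^{5/6}}^\infty N_{2n}(h)\,dh\le Cn^{5/6}.$$
Summing over $n=2^i\ell^2$, we get $\Lambda_{\ell^2}-\Lambda\le C\ell^{-1/3}$.

Let $\bar\lambda$ be the Birkhoff average of the nonnegative function
$\ell^{-2}\log\|Df^{\ell^2}\|$. Then $\bar\lambda\ge\lambda$ almost
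everywhere, and we can fix a realization with
$$\int(\bar\lambda-\lambda)\,dm\le C\ell^{-1/3}.$$
Suppose that $f^{i\ell}x$ is good for $0<i<\ell$, and choose $v$ with
$|Df^\ell v|\ge|v|$. By induction on $i$, each later block of length $\ell$
expands this vector by at least $e^{0.9\chi\ell}$. Hence
$\ell^{-2}\log\|Df^{\ell^2}\|\ge0.8\chi$ outside a set of measure
$C\ell^{-2}$, and Markov's inequality gives
$m\{\bar\lambda<0.7\chi\}\le C\ell^{-2}$. The bad set is now controlled by
the drop:
$$m\{\lambda<\chi/2\}\le C\ell^{-2}+\frac5\chi\int(\bar\lambda-\lambda)\,dm
\le C\ell^{-2}+\frac C\chi\ell^{-1/3}.$$
This is less than $\delta$ for large $\ell$.
\end{proof}

\section{Simple peaks are rare}\label{rare}

A peak of height $H$ requires an expanded direction and a contracted
direction to agree up to an angle of about $e^{-2H}$. For $H=H_j$, the term
$V_j$ changes this angle by $R_j$ times as much. The orbit may hit the same
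small arc many times, but by~\eqref{positive} all these impacts act with the
same sign. What has to be shown is that the other effects of $V_j$ are
negligible.

Fix $j\ge j_0$ and write
$$H=H_j,\quad R=R_j,\quad b=b_j,\quad Q=q_{j-1},\quad n=H^{6/5},\quad
\sigma=e^{-2H},\quad\rho=\frac1{RQ}.$$
Note that $b=R\sigma$. We write $X\lesssim Y$, or $X=O^*(Y)$, if
$|X|\le H^CY$. Every power of $H$ is $R^{o(1)}$, and $R=e^{o(H)}$.

We condition on the $V_i$ with $i<j$. Let $g$ be the billiard map of
$p+\sum_{i<j}V_i$, and let $V=\sum_{i\ge j}V_i$. By~\eqref{Vj},
\begin{equation}\label{V}
|V|+|V'|\le C\sigma\rho,\quad |V''|\le Cb,\quad |V''-V_j''|\le\sigma,\quad
|V_j'''|\le CbR^2/\rho .
\end{equation}
Call a line \emph{steep} if it hits the table of $g$ with
$\sin\theta\ge\frac12H^{-2}$. The support function of this table has degree
at most $Q$. So on the strip $|\operatorname{Im}\psi|\le1/Q$ it is bounded by
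$C$ together with its first two derivatives, and its third derivative is
bounded by $CQ$. By~\eqref{L} and the inverse function theorem, $g$ extends
holomorphically to the complex ball of radius $H^{-C}/Q$ around each steep
line, with $\|Dg\|\lesssim1$. For the same reason, if a line hits $\tilde p$
with $\sin\theta\ge H^{-2}$, then all lines within $O^*(\rho)$ of it are
steep.

\subsection{Distortion along typical segments}

For an interval $J$, let $D(J)$ be the complex disc with the same centre and
with radius $|J|$.

\begin{lem}\label{sublevel}
Let $u:D(J)\to\mathbb C^2$ be holomorphic with $|u|\le e^r$, where $r\ge1$.
Then $\{s\in J:|u(s)|\le1\}$ is covered by at most $Cr^3$ intervals
$J'\subset J$ such that $D(J')\subset D(J)$ and $|u|\le10$ on $D(J')$.
\end{lem}

\begin{proof}
A Taylor polynomial $u_1$ of degree $d\le Cr$ is within $1/2$ of $u$ on the
concentric disc of radius $\frac34|J|$. The set $\{s\in J:|u_1|^2<4\}$
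consists of at most $2d+1$ intervals. If $J_1$ is one of them, Bernstein's
inequality for ellipses gives $|u_1|\le4$ within distance $|J_1|/(Cd^2)$ of
$J_1$. Cut $J_1$ into $O(d^2)$ equal pieces.
\end{proof}

Let $e$ be a unit vector. We call the pair $(x,e)$ \emph{regular} if the
following holds for every $k\le n$ such that $x,\dots,g^{k-1}x$ are steep.
For $t\le k$, the curve $z\mapsto g^t(x+ze)$ extends holomorphically to the
disc
$$|z|<R^{1/8}\rho\,\big/\max_{s\le k}|Dg^s(x)e|,$$
and on this disc its derivative differs from $Dg^t(x)e$ by at most
$\frac1{10}|Dg^t(x)e|$.

\begin{lem}\label{yomdin}
For each $e$, the lines $x$ such that $(x,e)$ is not regular form a set of
measure at most $R^{-1/2}$.
\end{lem}

\begin{proof}
Fix $k\le n$, a power of two $M$ with $1\le M\le H^{Cn}$, and a straight
curve $\gamma_0(s)=x_0+se/M$. Put $\gamma_t=g^t\circ\gamma_0$ and
$r=\lceil\sqrt n\rceil$. Let $J_0$ be an interval of length
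$\exp(-r\log^2H)/Q$, which is $R^{-o(1)}/Q$. Let $E$ be the set of $s\in J_0$
such that $\gamma_t(s)$ is steep for $t<k$ and $|\gamma_t'(s)|\le1$ for
$t\le k$.

Suppose that $J\subset J_0$ meets $E$, that $\gamma_0,\dots,\gamma_t$ are
holomorphic on $D(J)$, and that $|\gamma_t'|\le10$ there. This holds for
$t=0$ and $J=J_0$. The next $r$ curves, up to time $k$, are then holomorphic
on $D(J)$ with derivatives bounded by $H^{Cr}$. Indeed their images have
diameter at most $H^{Cr}|J_0|\ll H^{-C}/Q$, so they stay in the balls where
$g$ is holomorphic. By Lemma~\ref{sublevel}, $E\cap J$ is covered by $H^C$
intervals which have the same property at time $t+r$. Iterating, we cover $E$
by $H^{Cr}$ intervals on whose discs all the $\gamma_t'$, $t\le k$, are
holomorphic and bounded by $H^{Cr}$.

On each of these intervals, apply Lemma~\ref{sublevel} to $\gamma_t'/a$, for
each $t\le k$ and each power of two $a\in[H^{-Cn},1]$. This produces
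$H^{Cr}=R^{o(1)}$ intervals in all. For each $s\in E$ and $t\le k$, one of
them contains $s$ and has $|\gamma_t'|\le20|\gamma_t'(s)|$ on its disc. The
intervals shorter than $R^{1/4}\rho$ cover a proportion at most
$R^{-3/4+o(1)}$ of $J_0$. If $s\in E$ lies in none of these short intervals,
Cauchy's estimate gives
$$|\gamma_t'(z)-\gamma_t'(s)|\le CR^{-1/8}|\gamma_t'(s)|\qquad
\text{for } |z-s|<2R^{1/8}\rho,\ t\le k .$$
This is the required property at $x=\gamma_0(s)$ when
$M/2<\max_{t\le k}|Dg^t(x)e|\le M$. We conclude by Fubini's theorem and a sum
over the $O^*(1)$ values of $k$ and $M$.
\end{proof}

\subsection{A normal form}

Let $(x,e)$ be regular and let $u$ be a positive multiple of $e$. Put
$x_t=g^tx$, $u_t=Dg^tu$ and $\alpha_t=|u_t|$. Assume that $k\le n$, that
$x_t$ is steep for $t<k$, and that $\alpha_t\lesssim1$ for $t\le k$. Let
$(\psi_t,\theta_t)$ be the impact of $x_t$ on the table of $g$, and let
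$(\dot\psi_t,\dot\theta_t)$ be its derivative along $u_t$.

In the positive orthonormal frame whose first vector is $u_t/\alpha_t$, write
$$g^t(x+\rho zu)=x_t+\rho\alpha_t\big(X_t(z),Y_t(z)\big).$$
For complex $|z|<1$, the derivative $(X_t',Y_t')$ is within $1/10$ of its
value $(1,0)$ at $z=0$. We use the charts
$$\Phi_t(z,\eta)=x_t+\rho\alpha_t\Big(X_t(z),\ Y_t(z)+\frac
y{X_t'(z)}\Big),\qquad y=\frac\eta{\alpha_t^2}.$$
They do not depend on $V$, and they all have Jacobian $\rho^2$. In the
variables $(z,y)$ and near the origin,
\begin{equation}\label{DPhi}
D\Phi_t=\rho\alpha_t\big(\mathrm{Id}+O(|z|+|y|)\big).
\end{equation}

\begin{lem}\label{normal}
Let $t<k$ and $\alpha=\alpha_t\ge R\sigma$. Let $(z,\eta)$ be real with
$d:=|z|+|y|\le1/R$. Then $G_t=\Phi_{t+1}^{-1}\circ f\circ\Phi_t$ is defined
at $(z,\eta)$, and
$$G_t(z,\eta)=\big(z+O^*(|y|+\sigma/\alpha),\ \eta+O^*(|\eta y|+\sigma\alpha)
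\big),$$
$$DG_t(z,\eta)=\mat{1+O^*(\kappa)}{\alpha^{-2}(\beta_t+O^*(|z|+\kappa))}
{\mu_t+O^*(|\eta y|+\sigma\alpha)}{1+O^*(\kappa)} .$$
Here $\kappa=|y|+\sigma/\alpha+b$, the number $\beta_t=O^*(1)$ depends
neither on $V$ nor on $(z,\eta)$, and
\begin{equation}\label{mu}
\mu_t=O^*(\alpha^2b),\qquad
\mu_t=2\sin\theta_t\,\dot\psi_t^2\,V_j''(\psi_t)+O^*(\sigma+bd+bR^2\alpha d).
\end{equation}
\end{lem}

\begin{proof}
Use the variable $y=\eta/\alpha^2$ in both the source and the target, and
rescale the plane near $x_t$ and $x_{t+1}$ by $\rho\alpha$. Since
$(\alpha_{t+1}/\alpha)^{\pm1}\lesssim1$, the charts, their inverses and $g$
become holomorphic maps on balls of radius $H^{-C}$, with derivatives
$O^*(1)$ up to order three.

The map $\Phi_{t+1}^{-1}\circ g\circ\Phi_t$ preserves area and fixes each
point of $\{y=0\}$. Hence it has the form $(z+O^*(|y|),y+O^*(y^2))$, and its
derivative is
$$\mat{1+O^*(|y|)}{\beta_t+O^*(d)}{O^*(y^2)}{1+O^*(|y|)} .$$
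By~\eqref{L} and~\eqref{V}, the impacts of a given line on the two tables
differ by $O^*(\sigma\rho)$. Before rescaling we therefore have
$|f-g|\lesssim\sigma\rho$ and $\|Df-Dg\|\lesssim b$. So replacing $g$ by $f$
changes the rescaled map by $O^*(\sigma/\alpha)$, and changes its derivative
by $D\Phi_{t+1}^{-1}(Df-Dg)D\Phi_t+O^*(\sigma/\alpha)$. Returning to the
variable $\eta$, we obtain the stated formulas, with $\mu_t=O^*(\alpha^2b)$
and
$$\mu_t=\omega\big(u_{t+1},(Df-Dg)u_t\big)+O^*(bd).$$
Here $Df-Dg$ is evaluated at $\Phi_t(z,\eta)$.

Let $\psi$ be the impact of this line on $\tilde p$. Up to errors
$O^*(Q\sigma\rho)$, which are $O^*(\sigma)$, the perturbation adds
$\pm V''(\psi)\sin\theta\;\partial_I\otimes d\psi$ to $DL_\pm$. Hence
$$(Df-Dg)u_t=V''(\psi)\sin\theta_t\,\dot\psi_t\,
\big(\partial_I+Dg(x_t)\partial_I\big)+O^*(\sigma+bd).$$
Now $\omega(u_{t+1},\partial_I)=\dot\psi_t+\dot\theta_t$, while
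$\omega(u_{t+1},Dg\,\partial_I)=\omega(u_t,\partial_I)
=\dot\psi_t-\dot\theta_t$. Their sum is $2\dot\psi_t$. Finally
$|\psi-\psi_t|\lesssim\rho(\alpha d+\sigma)$, so~\eqref{V} gives
$V''(\psi)=V_j''(\psi_t)+O^*(\sigma+bR^2\alpha d)$. This proves~\eqref{mu}.
\end{proof}

\subsection{Proof of Proposition~\ref{wegner}}

Choose two independent uniformly distributed unit vectors $e,e'$. By
Lemma~\ref{yomdin} and the $g$-invariance of area, we may discard a set of
triples $(x,e,e')$ of measure $O^*(R^{-1/2})$ and assume that $(x,e)$ and all
the pairs $(g^tx,e')$, $t\le n$, are regular. This condition does not involve
$V$.

\medskip\noindent\emph{Step 1: the shape of a simple peak.}
Let $x\in S_j$, and let $[0,k]$ be the corresponding peak of a vector $v$.
Normalize $v$ so that $w$ has maximum $0$ on $[0,k]$, attained at $t_*$. By
minimality, $w_t>-H$ for $0<t<k$. Since $\|Df\|\lesssim1$ along the segment,
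$w_0$ and $w_k$ are $-H+O(\log H)$. If $s<t<s'$, then
$\min(w_s,w_{s'})-w_t<\frac23H$, for otherwise $[0,t]$ and $[t,k]$ would both
be $\frac23H$-peaks. By~\eqref{triangular},
$$e^{w_t-w_0}\le\|Df^t(x)\|\lesssim e^{w_t-w_0}.$$
With probability at least $1/2$, we have $|Df^te|\ge\|Df^t\|/(10n)$ for all
$t\le k$. In this case put $u=e^{-H}e$ and $\tilde u_t=Df^tu$. On $[0,k]$ we
get
\begin{equation}\label{shape1}
e^{-H}\lesssim|\tilde u_t|\lesssim1,\qquad 1\lesssim|\tilde u_{t_*}|,\qquad
|\tilde u_k|\lesssim e^{-H},
\end{equation}
\begin{equation}\label{shape2}
|\tilde u_s|\,|\tilde u_{s'}|\lesssim e^{5H/3}|\tilde u_t|^2
\qquad(s\le t\le s').
\end{equation}
Let $T$ be the first time after $t_*$ with $|\tilde u_T|\le Re^{-H}$. Then
$Re^{-H}\lesssim|\tilde u_T|$, and
\begin{equation}\label{shape3}
\sigma\,|\tilde u_s|/|\tilde u_t|^2\lesssim R^{-2}\qquad(s\le t\le T).
\end{equation}
For $t\le t_*$ this follows from~\eqref{shape2} with $s'=t_*$, and for
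$t>t_*$ it follows from the definition of $T$.

For $t\ge T$, \eqref{shape2} applied to $t_*\le T\le t$ gives
$|\tilde u_t|\lesssim R^2e^{-H/3}$. By~\eqref{triangular}, the matrices
$B_i=Df^i(f^Tx)$ satisfy
\begin{equation}\label{tail}
\|B_i\|\lesssim R^3e^{2H/3}\quad(0\le i\le k-T),\qquad \|B_{k-T}\|\lesssim R .
\end{equation}
With probability at least $1/2$ over $e'$, we also have
$|B_ie'|\ge1/(10n)$ for all these $i$.

By Fubini's theorem, it is now enough to prove the following. For fixed
$(x,e,e')$ and fixed $t_*,T,k$, the probability over $V$ that all the
properties listed in this step hold is $O^*(1/R)$. Indeed, we then get
$\E\,m(S_j)\lesssim R^{-1/2}+R^{-1}$. In Steps 2 and 3 we assume that these
properties hold.

\medskip\noindent\emph{Step 2: up to time $T$.}
Use the charts associated with $(x,u)$. Write $f^tx=\Phi_t(z_t,\eta_t)$ and
$\rho\tilde u_t=D\Phi_t(\dot z_t,\dot\eta_t)$. The initial values are $(0,0)$
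and $(1,0)$. Put $M_t=\max_{s\le t}\alpha_s$ and
$d_t=|z_t|+|\eta_t|/\alpha_t^2$. We prove by induction that, for $t\le T$,
the chart $\Phi_t$ is defined and
\begin{equation}\label{boot}
d_t\le1/R,\qquad|\dot z_t|\le2,\qquad
\tfrac12\le\alpha_t/|\tilde u_t|\le2 .
\end{equation}

Suppose that this holds before time $t$. Then $x_0,\dots,x_{t-1}$ are steep.
Since $(\alpha_t/\alpha_{t-1})^{\pm1}\lesssim1$, the numbers
$\alpha_0,\dots,\alpha_t$ obey the same bounds \eqref{shape1}--\eqref{shape3}
as the $|\tilde u_s|$, with constants which do not depend on $t$. So
Lemma~\ref{normal} applies to all steps before $t$. There are at most $n$
steps, so any product of factors $1+O^*(1/R)$ over them is at most $2$.
Summing the increments, we obtain successively
$$|\eta_t|\lesssim\sigma M_t,\qquad
d_t\lesssim\sigma\max_{s\le t}\frac{M_s}{\alpha_s^2}\lesssim R^{-2},$$
$$|\dot\eta_t|\lesssim bM_t,\qquad
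|\dot z_t-1|+\frac{|\dot\eta_t|}{\alpha_t^2}\lesssim R^{-1}.$$
Together with~\eqref{DPhi}, these give~\eqref{boot} at time $t$.

By~\eqref{shape2}, the bound for $d_t$ also gives
$\alpha_td_t\lesssim\sigma e^{5H/3}=e^{-H/3}$. So the error in~\eqref{mu} is
$O^*(\sigma)$. Summing the increments of $\dot\eta$ once more, and using
$b/R=\sigma$, we find
$$\dot\eta_T=\Sigma+O^*(\sigma),\qquad\text{where}\quad
\Sigma=\sum_{t<T}2\sin\theta_t\,\dot\psi_t^2\,V_j''(\psi_t).$$
Recall that $\alpha_T^2$ equals $R^2\sigma$ up to a power of $H$.
By~\eqref{DPhi}, the oriented angle from $u_T$ to $\tilde u_T$ is
\begin{equation}\label{angle}
\Sigma/\alpha_T^2+O^*(R^{-2}),
\end{equation}
and this is $O^*(1/R)$. Moreover $|f^Tx-x_T|\lesssim\rho e^{-H}$.

\medskip\noindent\emph{Step 3: after time $T$.}
Let $A=Dg^{k-T}(x_T)$, a matrix which does not depend on $V$. We claim that
\begin{equation}\label{frozen}
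\|B_{k-T}-A\|\lesssim Re^{-H/6}.
\end{equation}
Put $a=e^{-5H/6}$ and use the charts associated with $(x_T,ae')$. Denote
their scales by $\alpha_i'$. By~\eqref{tail} and the choice of $e'$, we have
$a\lesssim a|B_ie'|\le1$. The point $f^Tx$ has $d\lesssim e^{-H/6}$ in the
first chart.

We argue by induction as in Step 2. As long as $d\le1/R$ and $\alpha_i'$ is
within a factor $2$ of $a|B_ie'|$, Lemma~\ref{normal} gives
$|\eta|\lesssim a^2e^{-H/6}$ and $d\lesssim e^{-H/6}$ along the $f$-orbit. In
the variables $(z,\eta/a^2)$, it also gives
$$DG_i=\mat1{\beta_i(a/\alpha_i')^2}01+O^*(e^{-H/6}).$$
The leading matrices are the derivatives of $g$ at the origins of the charts.
They are unipotent, so all their partial products are $O^*(1)$. Hence the
products of the $DG_i$ differ from them by $O^*(e^{-H/6})$. By~\eqref{DPhi},
this gives $a|B_ie'|/\alpha_i'=1+O^*(e^{-H/6})$ at the next time, which
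closes the induction. At the last time $\alpha'_{k-T}\lesssim Ra$,
by~\eqref{tail}. Returning to the original coordinates, we
obtain~\eqref{frozen}.

\medskip\noindent\emph{Step 4: conclusion.}
By~\eqref{shape1} and~\eqref{frozen}, we have
$|A\tilde u_T|\lesssim R^{-1}|\tilde u_T|$. Since $\det A=1$, any two
directions with this property make an angle $O^*(R^{-2})$. So,
by~\eqref{angle}, $\Sigma$ lies in an interval of length $O^*(\sigma)$ which
does not depend on $V$.

On the other hand,
$$\Sigma=b\sum_i\xi_{j,i}\,\Gamma_i,\qquad
\Gamma_i=\sum_{t<T}2\sin\theta_t\,\dot\psi_t^2\,W_j(\psi_t-2\pi i/q_j),$$
and the coefficients $\Gamma_i$ do not depend on $V$. A line is determined by
the two ends of its chord, and the chord of $x_{t_*}$ has length at least
$H^{-C}$. Therefore
$$1\lesssim\alpha_{t_*}\lesssim|\dot\psi_{t_*-1}|+|\dot\psi_{t_*}| .$$
So there is $t<T$ with $\sin\theta_t\,\dot\psi_t^2\ge H^{-C}$. Choose $i$
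such that $2\pi i/q_j$ is within $\pi/q_j$ of $\psi_t$. All the $\dot\psi_s$
are $O^*(1)$, so~\eqref{positive} gives $\Gamma_i\ge H^{-C}-O^*(1/R)$, and
hence $1\lesssim\Gamma_i$. Condition on all the variables other than
$\xi_{j,i}$. The probability that $\Sigma$ lies in the given interval is then
$O^*(\sigma/b)=O^*(1/R)$, as required. \qed

\bigskip

It remains to derive Corollary~\ref{entropy}. For a $C^\infty$ table, Pesin's
formula states that $h_m(f)=\int\lambda\,dm$ (see \cite{Pe}, and \cite{KS}
for billiards). So the tables of Theorem~\ref{main} have entropy at least
$(1-\delta)\chi$. By the same references, if $\{\lambda>0\}$ has positive
measure, it is a countable union, modulo zero, of sets of positive measure on
each of which some iterate of $f$ is Bernoulli. The invariant curves are
provided by Lazutkin's theorem~\cite{La}.

\end{document}
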